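# The low degrees are definable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the class of low degrees is first-order definable, without parameters, in the partial order of the computably enumerable degrees and in the partial order of the degrees below $\mathbf 0'$. This was the one class of the high/low hierarchy not known to be definable in these structures. The main step is a new non-inversion theorem for the Turing jump.

## 1. Introduction

Let $\mathcal R$ be the partial order of the computably enumerable (c.e.) Turing degrees, and let $\mathcal D(\le\mathbf 0')$ be the partial order of the $\Delta^0_2$ degrees. For $n\ge1$, a degree $\mathbf x\le\mathbf 0'$ belongs to $\mathbf L_n$ if $\mathbf x^{(n)}=\mathbf 0^{(n)}$, and to $\mathbf H_n$ if $\mathbf x^{(n)}=\mathbf 0^{(n+1)}$. The members of $\mathbf L_1$ are the *low* degrees.

Kučera and Slaman [5] characterized the ideals of $\mathcal D(\le\mathbf 0')$ that have a low upper bound, and asked for a characterization in $\mathcal R$. Their criterion uses enumerations and growth rates of functions. Behind such questions lies a more basic one: can the ordering itself recognize lowness?

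### Previous results

Shore [10] proved that $\mathbf L_n$ and $\mathbf H_n$ are definable in $\mathcal D(\le\mathbf 0')$ for $n\ge3$. Nies, Shore and Slaman [7] proved that every arithmetical relation on $\mathcal R$ that is invariant under the double jump is definable in $\mathcal R$. They deduced that $\mathbf L_n$ is definable for $n\ge2$ and $\mathbf H_n$ for $n\ge1$. The same results hold in $\mathcal D(\le\mathbf 0')$; see Shore [12].

This left $\mathbf L_1$, which is not invariant under the double jump. To my knowledge its definability has remained open in both structures. In the 1990s Cooper announced that $\mathbf L_1$ is *not* definable in $\mathcal R$, on the basis of an automorphism construction that was never verified (see [13]).

In the richer structure of the $\Sigma^0_2$ enumeration degrees, all jump classes are definable by work of Ganchev and Soskova [4]. The recent rigidity theorem for the global Turing degrees [8] does not apply to our two structures, whose automorphisms are not known to extend to all degrees.

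### New results

Throughout, $\mathcal S$ denotes either $\mathcal R$ or $\mathcal D(\le\mathbf 0')$. For $\mathbf a\in\mathcal S$ put
$$
\mathrm{DJ}(\mathbf a)=\{\mathbf y'':\mathbf y\in\mathcal S,\ \mathbf y\le\mathbf a\}.
$$

**Theorem A.** *A degree $\mathbf x\in\mathcal S$ is low if and only if*
$$
(\forall\mathbf n\in\mathcal S)(\exists\mathbf m\in\mathcal S)\ \big[\,\mathbf x\le\mathbf m\ \text{ and }\ \mathrm{DJ}(\mathbf m)=\mathrm{DJ}(\mathbf n)\,\big].\tag{$*$}
$$
*Consequently, $\mathbf L_1$ is first-order definable without parameters in $(\mathcal R,\le)$ and in $(\mathcal D(\le\mathbf 0'),\le)$.*

Theorem A follows from the next theorem, relativized to $\mathbf 0'$.

**Theorem B.** *For every c.e. degree $\mathbf t>\mathbf 0$ there is a c.e. degree $\mathbf n$ with the following property. If $\mathbf m\ge\mathbf t$ is c.e. and $\mathbf m'=\mathbf n'$, then there is a c.e. degree $\mathbf p\le\mathbf m$ such that no degree $\mathbf q\le\mathbf n$ satisfies $\mathbf q'=\mathbf p'$.*

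**Corollary C.**

1. *All the classes $\mathbf L_n$ and $\mathbf H_n$ are definable without parameters in $\mathcal S$.*
2. *Every automorphism of $\mathcal S$ maps $\mathbf L_1$ onto itself.*
3. *There is a single sentence that holds in $(\mathcal S,\le,I)$ exactly when the ideal $I$ has a low upper bound in $\mathcal S$.*
4. *There is a nonzero ideal of $\mathcal R$ that consists of low degrees and is definable without parameters.*

*Proof.* Parts 1–3 are immediate from Theorem A and [7, 12]. For part 4, take the *almost deep* degrees: those $\mathbf a\in\mathcal R$ such that $\mathbf a\vee\mathbf w$ is low for every low $\mathbf w\in\mathcal R$. They form an ideal of low degrees, which is definable by Theorem A. It is nonzero by Cholak, Groszek and Slaman [3]. ∎

### Sources of the method

The sets $\mathrm{DJ}(\mathbf a)$ occur in the definition of $\mathbf H_1$ in [7]. Belanger and Shore [2] studied the set of jumps of the degrees below a c.e. degree as a possible route to the rigidity of $\mathcal R$. They showed that this set does not always determine the degree. Theorem B shows that every proper upper cone of $\mathcal R$ nevertheless omits one of its possible values.

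Earlier non-inversion theorems are due to Soare and Stob [15] and Shore [11]. Our construction alternates between two sides and always protects one of them. This idea comes from the minimal pair method, and from Lempp and Slaman's proof that there is no nonzero deep degree [6].

## 2. Theorem B implies Theorem A

We write "$\mathbf a$ is CEA $\mathbf z$" if $\mathbf a$ is c.e. in $\mathbf z$ and $\mathbf a\ge\mathbf z$. We use three published results.

**(F1)** The relation $\mathbf y''=\mathbf z''$ is definable without parameters in $\mathcal R$ [7] and in $\mathcal D(\le\mathbf 0')$ [12].

**(F2)** *Robinson's jump interpolation theorem* ([9]; see also [14, Chapter VIII]), relativized to a degree $\mathbf z$. Suppose that $\mathbf c<\mathbf d$ are CEA $\mathbf z$, and that $\mathbf s\ge\mathbf c'$ is c.e. in $\mathbf d$. Then there is a degree $\mathbf y$, CEA $\mathbf z$, with $\mathbf c\le\mathbf y\le\mathbf d$ and $\mathbf y'=\mathbf s$.

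**(F3)** Every degree $\mathbf a$ with $\mathbf a''\ne(\mathbf a\vee\mathbf 0')'$ is CEA some 1-generic degree [1]. Since 1-generic degrees below $\mathbf 0'$ are low, every $\mathbf a\le\mathbf 0'$ with $\mathbf a''>\mathbf 0''$ is CEA some low degree.

**Lemma 2.1.** *For every $\mathbf a\in\mathcal S$,*
$$
\mathrm{DJ}(\mathbf a)=\{\mathbf s\ge\mathbf 0'':\mathbf s\text{ is c.e. in }\mathbf a'\}.
$$
*In particular, $\mathrm{DJ}(\mathbf a)$ depends only on $\mathbf a'$.*

*Proof.* If $\mathbf y\le\mathbf a$, then $\mathbf y''$ is above $\mathbf 0''$ and is c.e. in $\mathbf y'\le\mathbf a'$.

Conversely, let $\mathbf s\ge\mathbf 0''$ be c.e. in $\mathbf a'$. If $\mathbf a''=\mathbf 0''$, then $\mathbf s=\mathbf 0''\in\mathrm{DJ}(\mathbf a)$. So assume $\mathbf a''>\mathbf 0''$.

Then $\mathbf 0'<\mathbf a'$, and both degrees are CEA $\mathbf a$. Apply (F2) with $(\mathbf z,\mathbf c,\mathbf d)=(\mathbf a,\mathbf 0',\mathbf a')$. This gives a degree $\mathbf b\ge\mathbf 0'$, c.e. in $\mathbf a$, with $\mathbf b'=\mathbf s$.

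Choose a low degree $\mathbf g$ such that $\mathbf a$ is CEA $\mathbf g$. If $\mathcal S=\mathcal R$, take $\mathbf g=\mathbf 0$; otherwise use (F3). Then $\mathbf g<\mathbf a$ and $\mathbf b\ge\mathbf g'$. Now (F2) with $(\mathbf z,\mathbf c,\mathbf d)=(\mathbf g,\mathbf g,\mathbf a)$ gives $\mathbf y\in\mathcal S$ with $\mathbf y\le\mathbf a$ and $\mathbf y'=\mathbf b$. Hence $\mathbf y''=\mathbf s$. ∎

*Proof of Theorem A from Theorem B.* Suppose that $\mathbf x$ is low, and let $\mathbf n\in\mathcal S$. Then $\mathbf x<\mathbf 0'$, and $\mathbf n'$ is c.e. in $\mathbf 0'$ and above $\mathbf x'$. Apply (F2) with $\mathbf c=\mathbf x$ and $\mathbf d=\mathbf 0'$, taking $\mathbf z=\mathbf 0$ if $\mathcal S=\mathcal R$ and $\mathbf z=\mathbf x$ otherwise. We obtain $\mathbf m\in\mathcal S$ with $\mathbf m\ge\mathbf x$ and $\mathbf m'=\mathbf n'$. By Lemma 2.1, $\mathrm{DJ}(\mathbf m)=\mathrm{DJ}(\mathbf n)$. So $(*)$ holds.

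Now suppose that $\mathbf x$ is not low. Then $\mathbf x'$ is CEA $\mathbf 0'$ and strictly above $\mathbf 0'$. The proof of Theorem B relativizes to any oracle. Relative to $\mathbf 0'$, with $\mathbf t=\mathbf x'$, it gives a degree $\mathbf u$, CEA $\mathbf 0'$, with the following property.

> $(\dagger)$ If $\mathbf v\ge\mathbf x'$ is CEA $\mathbf 0'$ and $\mathbf v'=\mathbf u'$, then there is $\mathbf p\in[\mathbf 0',\mathbf v]$ such that no $\mathbf q\in[\mathbf 0',\mathbf u]$ satisfies $\mathbf q'=\mathbf p'$.

By Sacks's jump theorem, a special case of (F2), there is a c.e. degree $\mathbf n$ with $\mathbf n'=\mathbf u$. Suppose that some $\mathbf m\in\mathcal S$ satisfies $\mathbf m\ge\mathbf x$ and $\mathrm{DJ}(\mathbf m)=\mathrm{DJ}(\mathbf n)$. Comparing the greatest elements of these sets gives $\mathbf m''=\mathbf n''$. So $(\dagger)$ applies to $\mathbf v=\mathbf m'$ and gives a degree $\mathbf p$.

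The degree $\mathbf p'$ is above $\mathbf 0''$ and c.e. in $\mathbf m'$. By Lemma 2.1 it lies in $\mathrm{DJ}(\mathbf m)=\mathrm{DJ}(\mathbf n)$. Thus $\mathbf p'=\mathbf y''$ for some $\mathbf y\le\mathbf n$, and $\mathbf q=\mathbf y'$ contradicts $(\dagger)$. So $(*)$ fails.

Finally, $\mathrm{DJ}(\mathbf m)\subseteq\mathrm{DJ}(\mathbf n)$ says that $(\forall\mathbf y\le\mathbf m)(\exists\mathbf z\le\mathbf n)\,[\mathbf y''=\mathbf z'']$. By (F1), condition $(*)$ is therefore first-order in $(\mathcal S,\le)$. ∎

The rest of the paper proves Theorem B.

## 3. The requirements

A *c.e. operator* $U$ assigns to each oracle $Y$ the domain $U^Y$ of a fixed Turing functional with oracle $Y$. We first express equality of jumps in a form suited to a construction.

**Definition.** Let $F,X,Y\subseteq\omega$. A pair $(U,V)$ of c.e. operators is a *mirror* for $(F,X,Y)$ if the following hold for every $\lambda\in\omega$.

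- **(M1)** If $\lambda\in F$, then $\langle\lambda,j\rangle\in U^Y$ for all $j$.
- **(M2)** For all $j$, if $\langle\lambda,j\rangle\in U^Y$, then $\langle\lambda,j\rangle\in V^X$.
- **(M3)** If $\langle\lambda,j\rangle\in V^X$ for all $j$, then $\lambda\in F$.

**Lemma 3.1.** *Suppose that $F$ is c.e. in $X$, and that $Z'\equiv_TX'$ for some $Z\le_TY$. Then $(F,X,Y)$ has a mirror.*

*Proof.* Since $F\le_TZ'$, the set $F$ is $\Pi^0_2(Z)$. So there is a $Z$-c.e. set $E$ with
$$
\lambda\in F\iff\forall a\ \langle\lambda,a\rangle\in E .
$$
Since $E\le_TZ'\le_TX'$, the set $E$ is $\Pi^0_2(X)$. So there is an $X$-c.e. set $H$ with
$$
\langle\lambda,a\rangle\in E\iff\forall b\ \langle\lambda,\langle a,b\rangle\rangle\in H .
$$
As $E$ is c.e. in $Y$, we can choose $U$ with $U^Y=\{\langle\lambda,\langle a,b\rangle\rangle:\langle\lambda,a\rangle\in E\}$. Choose $V$ with $V^X=H$. The two equivalences give (M1)–(M3). ∎

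Fix a noncomputable c.e. set $T$ of degree $\mathbf t$. We will build c.e. sets $N_0$ and $N_1$.

Let $d=(W_0,W_1,U_0,V_0,U_1,V_1)$ range over all tuples of indices for two c.e. sets and four c.e. operators. Put $M^d_i=T\oplus W_i$ for $i<2$. For each $d$ we will also build c.e. sets
$$
P^d_0\le_TM^d_0,\qquad P^d_1\le_TM^d_1 .
$$
For each set $X$ that we build, we will define a set $F(X)$ that is c.e. in $X$.

There is one requirement for each tuple $e=(d,U_2,V_2,U_3,V_3)$, where the last four entries are indices of c.e. operators. It concerns four *channels* $c=0,1,2,3$, each with two sets:

| $c$ | $0$ | $1$ | $2$ | $3$ |
|---|---|---|---|---|
| $X_c$ | $N_0$ | $N_1$ | $P^d_0$ | $P^d_1$ |
| $Y_c$ | $M^d_0$ | $M^d_1$ | $N_0$ | $N_1$ |

The requirement is
$$
R_e:\quad\text{for some }c<4,\ (U_c,V_c)\text{ is not a mirror for }(F(X_c),X_c,Y_c).
$$

**Proposition 3.2.** *These sets can be built so that every $R_e$ holds.*

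*Proof of Theorem B from Proposition 3.2.* We claim that $\deg N_0$ or $\deg N_1$ has the required property.

Suppose not. Then for each $i<2$ there is a c.e. set $W_i\ge_TT$ with $W_i'\equiv_TN_i'$, such that every c.e. set computable from $W_i$ has the same jump degree as some set computable from $N_i$.

By Lemma 3.1, $(F(N_i),N_i,T\oplus W_i)$ has a mirror $(U_i,V_i)$. These choices determine a tuple $d$. Since $P^d_i\le_TW_i$, there is $Q_i\le_TN_i$ with $Q_i'\equiv_T(P_i^d)'$. By Lemma 3.1 again, $(F(P^d_i),P^d_i,N_i)$ has a mirror $(U_{2+i},V_{2+i})$. The resulting tuple $e$ violates $R_e$. ∎

## 4. The construction

We omit the superscript $d$ when it is clear. Computations at stage $s$ use the current approximations to their oracles and have use at most $s$. A *fresh* number is larger than the current stage and than every number used so far.

### 4.1 Markers

A strategy may *appoint* a fresh number as a *marker* for one of our sets $X$, and give it a *label*. The marker is *live* until it is enumerated into $X$ or *cancelled*. Only live markers are ever enumerated, and nothing else enters our sets. Define
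$$
F(X)=\{\lambda:\text{some }X\text{-marker with label }\lambda\text{ is not in }X\}.
$$
This set is c.e. in $X$.

Each $P^d_i$-marker is appointed with a *bound*, which is smaller than the marker. A live $P^d_i$-marker is enumerated exactly when a number below its bound enters $M^d_i$. Hence $P^d_i\le_TM^d_i$ by permitting.

### 4.2 The idea

Suppose that $(U,V)$ is a mirror for $(F(X),X,Y)$. If we appoint an $X$-marker and wait, (M1) forces $U$-computations from $Y$ to appear. Now enumerate the marker. By (M2), either $Y$ destroys those computations or $V$-computations from $X$ appear. If the second case occurs infinitely often and we preserve the $V$-computations, then (M3) fails. So, in effect, $Y$ must change whenever the marker is enumerated.

Call side $i$ *raised* when we have live markers for $N_i$ and $P_i$ and have seen the $U$-computations for both. We can lower this side by enumerating the $N_i$-marker. This forces $M_i$ to change, which enumerates the $P_i$-marker.

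If instead $M_i$ changes while the side is raised, the $P_i$-marker is enumerated first. The mirror now needs a change in $N_i$, and we refuse to make one.

We raise and lower the two sides alternately, always keeping one of them raised. Since $T$ is noncomputable and is coded into both $M_0$ and $M_1$, a change must eventually occur on a raised side.

### 4.3 The tree

The nodes are finite sequences of the outcomes
$$
0<1<2<3<\mathsf r<\mathsf w .
$$
The outcomes $0,1,2,3$ are *numerical*. The others stand for "retry" and "wait". A node $\beta$ is *to the right* of $\delta$, and $\delta$ is *to the left* of $\beta$, if $\gamma^\frown o\subseteq\delta$ and $\gamma^\frown o'\subseteq\beta$ for some $\gamma$ and some $o<o'$.

Fix a computable list of the requirements, and assign the $e$-th to all nodes of length $e$. Write $d(\alpha)$ for the tuple $d$ in the requirement of $\alpha$. A node $\alpha$ is *idle* if $\gamma^\frown\mathsf r\subseteq\alpha$ for some $\gamma$ with $d(\gamma)=d(\alpha)$.

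To *initialize* a node is to cancel its live markers, make its parameters undefined, and return it to instruction (1) below. All nodes begin in this state. A visited node $\alpha$ uses the following operations.

- To *clear at $o$* is to initialize every node to the right of $\alpha^\frown o$.
- To *pass $o$* is to clear at $o$ and then visit $\alpha^\frown o$.
- To *act at $o$* is to clear at $o$, then make the changes specified in the instruction, and then end the stage. "Act" alone means act at $3$.

**Stage $s$** begins with the *permitting phase*. We advance the enumerations of the sets $M_i^d$. We then enumerate every live $P_i^d$-marker whose bound exceeds a number that has just entered $M_i^d$.

Next we visit the root. A visited node of length $s$ ends the stage. Any other visited node passes $\mathsf w$ if it is idle, and otherwise executes one instruction of its program.

### 4.4 The program of a non-idle node $\alpha$

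The node works in *rounds*. It has labels $\lambda_0,\dots,\lambda_3$, and a number $k$ that is fixed during each round. Its $X_c$-markers receive the label $\lambda_c$. In the program, "the $X$-marker" means the one most recently appointed by $\alpha$.

We say that **$U_c$ answers** if currently $\langle\lambda_c,j\rangle\in U_c^{Y_c}$ for all $j\le k$. We say that **$V_c$ answers** if currently $\langle\lambda_c,j\rangle\in V_c^{X_c}$ for all $j\le k$.

Exactly one numbered instruction is executed per visit. Calls, returns and loop control only determine which instruction comes next. After passing $\mathsf w$, the node repeats the same instruction at its next visit.

**Main routine.**

**(1)** Act: start a round, let $k$ be the current stage, and give distinct fresh values to the undefined labels.

Next run $\mathrm{Raise}(0,0)$. Then, for $\ell=0,1,2,\dots$ and $i=\ell\bmod2$, run $\mathrm{Raise}(1-i,\ell+1)$ followed by (2).

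**(2)** Act: test whether the $P_i$-marker is live. If it is, run $\mathrm{Lower}(i)$ and continue with the next $\ell$. If it is not, leave the loop, run $\mathrm{Lower}(1-i)$, and go to (3).

**(3)** If $V_{2+i}$ answers, close the round with $c=2+i$. Otherwise pass $\mathsf w$.

**Subroutine $\mathrm{Raise}(i,\ell)$.**

**(4)** Act: appoint an $N_i$-marker.

**(5)** If $U_i$ does not answer, pass $\mathsf w$. Otherwise act at $\mathsf r$: appoint a $P_i$-marker. Its bound is the maximum of $2\ell$, the uses of the computations by which $U_i$ answers, and the bounds of all $P_i$-markers of other nodes that are still live.

**(6)** If the $P_i$-marker is no longer live, pass $\mathsf r$ and go back to (5). Otherwise, if $U_{2+i}$ answers, act and return. Otherwise pass $\mathsf w$.

**Subroutine $\mathrm{Lower}(i)$.**

**(7)** Act: enumerate the $N_i$-marker.

**(8)** If the $P_i$-marker is no longer live, act and return. Otherwise, if $V_i$ answers, close the round with $c=i$. Otherwise pass $\mathsf w$.

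**Closing a round.** To *close the round with $c$*, the node acts at $c$, as follows. It enumerates its remaining live $N_0$- and $N_1$-markers. If $c<2$, it also cancels its live $P_0$- and $P_1$-markers and makes $\lambda_2,\lambda_3$ undefined. It abandons any pending call, and its next instruction is (9).

**(9)** If $V_c$ answers, pass $c$. Otherwise end the stage. In either case the next instruction is (1).

This completes the construction.

## 5. Verification

The following facts are immediate from the program.

- A node has at most one live marker for each set.
- When a node begins to close a round with $c$, it has no live $X_c$-marker.
- After closing a round, a node has no live markers. In particular it has none when it passes a numerical outcome.

Call an answer *permanent* if its oracle never later changes below the uses involved. Since markers are fresh, an answer from one of our sets $X$ is permanent provided that no currently live $X$-marker is later enumerated.

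### 5.1 Interaction between nodes

**Lemma 5.1.**

(a) *Suppose that $\alpha$ has a live $N_i$-marker $\mu$ and clears at a numerical outcome. Immediately afterwards, no $N_i$-marker appointed later than $\mu$ is live.*

(b) *Suppose that a marker $\mu$ is enumerated into one of our sets $X$. At the end of that instruction or permitting phase, no $X$-marker appointed later than $\mu$ is live.*

*Proof.* (a) Suppose that such a marker $\nu$ is live. It belongs to some $\gamma\ne\alpha$. Because of the clearing, $\gamma$ is not to the right of $\alpha$, and it extends neither $\alpha^\frown\mathsf r$ nor $\alpha^\frown\mathsf w$.

Since appointing $\mu$, the node $\alpha$ has not been initialized and has not passed a numerical outcome. So $\gamma$ is not to the left of $\alpha$, and it does not extend $\alpha^\frown c$ for any numerical $c$.

Hence $\gamma^\frown o\subseteq\alpha$ for some $o$. If $o$ is numerical, then $\gamma$ passed $o$ at this stage and has no live markers. If $o\in\{\mathsf r,\mathsf w\}$, then $\gamma$ initialized $\alpha$ when it appointed $\nu$. Both cases are impossible.

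(b) For $X=N_i$ this follows from (a). For $X=P_i^d$, instruction (5) ensures that each later live marker has a bound at least as large as that of $\mu$. It is therefore enumerated in the same permitting phase. ∎

**Lemma 5.2.** *Let $\alpha$ be non-idle, and let $X$ be one of its sets $X_0,\dots,X_3$. Suppose that $\alpha^\frown o$ is not initialized after stage $s_0$. Immediately after $\alpha$ clears at $o$ at any later stage, every live $X$-marker appointed after $s_0$ belongs to $\alpha$ or to a node extending $\alpha^\frown o$.*

*Proof.* Let $\gamma$ own such a marker. It is not to the right of $\alpha^\frown o$, because of the clearing. It is not to the left, since visiting it would have initialized $\alpha^\frown o$. It remains to exclude the case $\gamma^\frown o'\subseteq\alpha$.

If $o'$ is numerical, then $\gamma$ has no live markers at this moment. If $o'=\mathsf w$, every appointment by $\gamma$ initializes $\alpha^\frown o$. If $o'=\mathsf r$, every appointment of an $N_0$- or $N_1$-marker by $\gamma$ initializes $\alpha^\frown o$. In this last case $d(\gamma)\ne d(\alpha)$, because $\alpha$ is not idle, so the other markers of $\gamma$ are not $X$-markers. ∎

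### 5.2 The true path

The next lemma is the only place where the noncomputability of $T$ is used.

**Lemma 5.3.** *No round runs through infinitely many values of $\ell$.*

*Proof.* Suppose that one does. Let $t_\ell$ be the stage at which its call $\mathrm{Raise}(\ell\bmod2,\ell)$ returns. The sequence $(t_\ell)$ is computable and increasing.

Put $i=\ell\bmod2$. The $P_i$-marker that the node holds at stage $t_\ell$ has bound at least $2\ell$. It is still live when test (2) is made in iteration $\ell$, and that test comes after stage $t_{\ell+1}$.

So no number below $2\ell$ enters $M_i=T\oplus W_i$ during $(t_\ell,t_{\ell+1}]$. In particular, no number below $\ell$ enters $T$ during that interval. As this holds for every $\ell$, the approximation to $T{\upharpoonright}\ell$ is correct at stage $t_\ell$. Thus $T$ is computable, a contradiction. ∎

**Lemma 5.4.** *There is an infinite path $f$ through the tree such that each node on $f$ is visited infinitely often and initialized finitely often. If $\alpha$ is non-idle and $\alpha^\frown o\subset f$, then one of the following holds.*

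1. *The outcome $o$ is numerical, and it is the least $c$ with which $\alpha$ closes infinitely many rounds.*
2. *The outcome is $\mathsf r$, and $\alpha$ goes back from (6) to (5) infinitely often within a single call of $\mathrm{Raise}$.*
3. *The outcome is $\mathsf w$, and $\alpha$ eventually waits forever at one of (3), (5), (6), (8).*

*Proof.* The root is visited at every stage and is never initialized. Suppose that $\alpha$ is visited infinitely often and initialized finitely often. After its last initialization, $\alpha^\frown o$ can be initialized only at a stage when $\alpha$ clears at an outcome less than $o$.

If $\alpha$ is idle, extend the path by $\mathsf w$. Assume now that it is not idle.

Suppose that $\alpha$ closes only finitely many rounds. By Lemma 5.3, its last round behaves as in case 2 or case 3. In case 2 it passes $\mathsf r$ infinitely often and eventually clears only at $\mathsf r$ and $\mathsf w$. In case 3 it eventually always passes $\mathsf w$. The corresponding successor is as required.

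Otherwise let $c$ be least such that $\alpha$ closes infinitely many rounds with $c$. Then $\alpha^\frown c$ is initialized finitely often. Suppose that it is also visited only finitely often. Choose $s_0$ after which it is neither initialized nor visited. Choose $s_1>s_0$ after which no marker appointed by stage $s_0$ is enumerated.

Consider a closing with $c$ after $s_1$. At that time $V_c$ answers, and $\alpha$ has no live $X_c$-marker. By Lemma 5.2, every $X_c$-marker that is live after the clearing was appointed by stage $s_0$. So the answer is permanent, and $\alpha$ passes $c$ at its next visit. This is a contradiction. ∎

### 5.3 The requirements are met

**Lemma 5.5.** *If $\alpha^\frown\mathsf r\subset f$, then (M1) fails for channel $0$ or channel $1$ of $\alpha$.*

*Proof.* The node $\alpha$ is not idle. Let $\mathrm{Raise}(i,\ell)$ be its call that never returns. The $N_i$-marker of this call stays live, so $\lambda_i\in F(N_i)$.

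Suppose that (M1) holds for channel $i$. Then $U_i$ answers at all sufficiently large stages, with fixed uses.

Every node extending $\alpha^\frown\mathsf r$ with the same tuple $d$ is idle. So, by Lemma 5.2, the live $P_i$-markers of other nodes that enter the calculation in (5) come from a fixed finite set. Hence there is a number $b$ exceeding all bounds chosen by $\alpha$ in this call.

Each time $\alpha$ goes back from (6) to (5), a new number below $b$ has entered $M_i$. This cannot happen infinitely often. ∎

**Lemma 5.6.** *If $\alpha$ is non-idle and $\alpha^\frown\mathsf w\subset f$, then (M1) or (M2) fails for some channel of $\alpha$.*

*Proof.* Suppose that (M1) and (M2) hold for all four channels. Consider the instruction at which $\alpha$ waits forever. In each case we show that the awaited computations converge on the true oracle. They are then present at all large stages, so the wait ends, a contradiction.

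*Instruction (5).* The $N_i$-marker stays live, so $\lambda_i\in F(N_i)$. By (M1), $U_i$ eventually answers.

*Instruction (6).* The $P_i$-marker stays live, so $\lambda_{2+i}\in F(P_i)$. By (M1), $U_{2+i}$ eventually answers.

*Instruction (8).* The $P_i$-marker stays live, so $M_i$ never changes below its bound after its appointment. The answer of $U_i$ seen at that appointment is therefore permanent. By (M2), $V_i$ eventually answers.

*Instruction (3).* Let $t$ be the stage at which the last call of $\mathrm{Raise}$ on side $i$ returned. At that stage $U_{2+i}$ answered, with oracle $N_i$, and $\alpha$ cleared at $3$. The $N_i$-marker $\mu$ of that call stays live forever.

By Lemma 5.1(a), every other $N_i$-marker live at the end of stage $t$ was appointed before $\mu$. By Lemma 5.1(b), none of these is enumerated later, since $\mu$ stays live. So the answer of $U_{2+i}$ is permanent. By (M2), $V_{2+i}$ eventually answers. ∎

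**Lemma 5.7.** *If $\alpha^\frown c\subset f$ with $c$ numerical, then (M3) fails for channel $c$ of $\alpha$.*

*Proof.* We first show that $\lambda_c$ has a final value $\lambda$, and that $\lambda\notin F(X_c)$.

If $c<2$, the final value is chosen in the first round after the last initialization of $\alpha$. From then on, each $N_c$-marker of $\alpha$ is enumerated by the end of its round.

If $c\ge2$, only finitely many rounds close with $0$ or $1$. The final value is chosen in the first round that follows all these rounds and the last initialization of $\alpha$. That round and all later ones close at (3). By that point all $P_0$- and $P_1$-markers of the round have been enumerated.

In both cases every marker with label $\lambda$ enters $X_c$. So $\lambda\notin F(X_c)$.

It remains to show that $\langle\lambda,j\rangle\in V_c^{X_c}$ for all $j$. Choose $s_0$ after which $\lambda_c=\lambda$ and $\alpha^\frown c$ is not initialized. A *$c$-moment* is a moment after $s_0$ at which $\alpha$, in passing $c$, has just cleared at $c$. At each $c$-moment $V_c$ answers, and the corresponding values of $k$ tend to infinity.

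Call a $c$-moment *clean* if no $X_c$-marker that is then live is later enumerated. At a clean moment the answer of $V_c$ is permanent. So it suffices to find arbitrarily late clean moments.

Take any $c$-moment that is not clean. Among the $X_c$-markers that are then live and are later enumerated, let $\mu$ be the earliest appointed. We claim that the first $c$-moment after the enumeration of $\mu$ is clean. Let $\nu$ be an $X_c$-marker that is live at this second moment.

- Suppose $\nu$ was appointed before $\mu$. Then it was also live at the first moment. By the choice of $\mu$, it is never enumerated.
- Suppose $\nu$ was appointed between the appointment and the enumeration of $\mu$. This contradicts Lemma 5.1(b).
- Suppose $\nu$ was appointed after the enumeration of $\mu$. The node $\alpha$ has no live markers at a $c$-moment, so by Lemma 5.2 the owner of $\nu$ extends $\alpha^\frown c$. But $\mu$ was enumerated either in a permitting phase or by an instruction that appoints nothing and ends the stage. So no node extending $\alpha^\frown c$ can appoint a marker between that enumeration and the next $c$-moment. This case is also impossible.

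The second moment is therefore clean. Hence $\langle\lambda,j\rangle\in V_c^{X_c}$ for all $j$, although $\lambda\notin F(X_c)$. ∎

*Proof of Proposition 3.2.* The construction is computable, so the sets $N_i$ and $P_i^d$ are c.e. We saw in §4.1 that $P_i^d\le_TM_i^d$ and that $F(X)$ is c.e. in $X$.

Given $e$, let $\alpha\subset f$ be the node assigned to $R_e$. If $\alpha$ is not idle, then $R_e$ holds by Lemmas 5.5–5.7.

If $\alpha$ is idle, there is $\gamma$ with $\gamma^\frown\mathsf r\subseteq\alpha$ and $d(\gamma)=d(\alpha)$. By Lemma 5.5, channel $0$ or channel $1$ of $\gamma$ is not a mirror. These two channels depend only on $d$, so $R_e$ holds again. ∎

This proves Theorem B. The argument is unchanged when a fixed oracle is available to the construction and to all enumerations, operators and reductions. In particular it holds relative to $\mathbf 0'$, as used in §2. The proof of Theorem A is complete.

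## 6. What remains open

Theorem A defines the class $\{\mathbf x:\mathbf x'=\mathbf 0'\}$. It does not define the binary relation $\mathbf x'=\mathbf y'$, and it does not decide whether $\mathcal R$ or $\mathcal D(\le\mathbf 0')$ is rigid. Our definition also relies, through (F1), on coded models of arithmetic, so a simple lattice-theoretic definition of lowness is still lacking. Finally, Corollary C gives a nonzero definable ideal of low c.e. degrees, but we do not know whether the ideal of $K$-trivial degrees, which motivated [5], is definable in either structure.
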